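# Falconer's distance theorem at the critical dimension, with endpoint length bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every even dimension $d$ we prove a lower bound for the length of a distance set that requires only a subpolynomial gain over dimension $d/2$. It applies to sets of Hausdorff dimension exactly $d/2$. It also gives the endpoint exponent, with an explicit constant, in the quantitative planar theorem of Cheng, Fang, Li, Qu and Xiao. Examples show that the planar bounds are nearly optimal.

## 1. Introduction

For compact $E\subset\mathbb R^d$ let $\Delta E=\{|x-y|:x,y\in E\}$, and let $|\Delta E|$ be its length. All balls are closed.

### Previous results

Falconer [F] conjectured that $\dim_HE>d/2$ implies $|\Delta E|>0$. In the plane, Wolff [W] reached the threshold $4/3$, and Guth, Iosevich, Ou and Wang [GIOW] reached $5/4$. OpenAI [O] proved the conjecture in all dimensions; further accounts are in [ILLLR] and [BIY]. These theorems all need a fixed power gain over dimension $d/2$. Some gain is necessary, since there are planar sets of dimension one with $|\Delta E|=0$ (see [BIY, §1]).

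The best uniform bound is due to Cheng, Fang, Li, Qu and Xiao [CFLQX]. Let $b(\eta)$ be the infimum of $|\Delta F|$ over compact subsets $F$ of the unit disc carrying a probability with $\nu(B(x,r))\le2r^{1+\eta}$. They prove that $b(\eta)>0$. They deduce that a planar set of diameter $D$ carrying a probability with $\mu(B(x,r))\le A(r/D)^{1+\varepsilon}$ satisfies
$$|\Delta E|\ge c_{\varepsilon,p}\,D\,A^{-p}\tag{1.1}$$
for every $p>1/\varepsilon$. They leave open the endpoint $p=1/\varepsilon$, the size of $b(\eta)$, and the optimality of the exponent.

### New results

Throughout, $d=2k$ is even, the constants $c,C>0$ depend only on $d$, and
$$\Phi(t)=\sqrt{t\log(e+t)}.$$
The function $\Phi$ is increasing and $\Phi(t)/t$ is decreasing, so $\Phi$ is subadditive.

**Theorem 1.** *Let $\mu$ be a probability on a compact set $E\subset B(0,1)\subset\mathbb R^d$. Let $0<\delta\le1$ and $\omega_0\ge\omega_1\ge\cdots$, and suppose that*
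$$\mu(B(x,2^{-n}\delta))\le\omega_n\,(2^{-n}\delta)^{d/2}\qquad(x\in\mathbb R^d,\ n\ge0).$$
*If $\sum_n\omega_n\le c$, then*
$$|\Delta E|\ge\frac{c\,\delta}{1+\sum_{n\ge0}e^{C\Phi(n)}\omega_n}.$$

**Corollary 2 (endpoint).** *Let $0<\varepsilon\le1$ and $A\ge1$. Let $E$ be a compact subset of a ball of radius $D$, carrying a probability with $\mu(B(x,r))\le A(r/D)^{d/2+\varepsilon}$ for $0<r\le D$. Then*
$$|\Delta E|\ge(\varepsilon/2)^{C/\varepsilon}\,D\,A^{-1/\varepsilon}.$$
*In particular, $b(\eta)\ge(\eta/2)^{C/\eta}$.*

**Corollary 3 (critical dimension).** *Let $h(r)=r^{d/2}e^{-C\Phi(\log(1/r))}$. If $E\subset\mathbb R^d$ is compact and $\mathcal H^h(E)>0$, then $|\Delta E|>0$.*

Every set of dimension greater than $d/2$ satisfies this hypothesis, and so do suitable Cantor sets of dimension exactly $d/2$. Thus Corollary 3 strictly strengthens the theorem of [O] in every even dimension.

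**Corollary 4 (finite sets).** *Let $1<s<2$, and let $P\subset[0,1]^2$ be a set of $n$ points with $n^{-2}\sum_{x\ne y}|x-y|^{-s}\le A$. Then $\Delta P$ contains a $1/n$-separated set of size at least $c_{s,A}\,n\,e^{-C\Phi(\log n)}$.*

The previous bound was $c_{s,A,\varepsilon}n^{1-\varepsilon}$, proved in [BIY] as an extension of [GSW].

**Theorem 5 (near optimality in the plane).**

(a) *$b(\eta)\le C\eta^{-1}(2/3)^{1/\eta}$. Hence $b(\eta)=\exp(-\eta^{-1+o(1)})$ as $\eta\to0$.*

(b) *For every $0<\varepsilon<1$, inequality (1.1) fails when $p<1/\varepsilon-1$.*

(c) *For $1/3<\varepsilon\le1/2$, inequality (1.1) holds for every $p>1/\varepsilon-1$.*

So the optimal planar exponent always lies in $[1/\varepsilon-1,\,1/\varepsilon]$. We determine it only in the range (c). We do not treat odd dimensions or pinned distances.

### Method and credit

The architecture of the proof is OpenAI's [O], as presented in [CFLQX] and [ILLLR]. One alternates between a distance energy and a spherical energy, shortens an interval of scales using directional tests, and pays with a potential involving two scales. That method builds on [M], [KS] and [GIOW]. The localization in Section 2 is from [CFLQX].

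The existing proofs use a bounded number of steps and lose a small power of the frequency $2^N$. We need about $\sqrt{N/\log N}$ steps, each losing only $N^{O(1)}$. Three changes make this possible.

1. The directional cutoffs are positive analytic functions with controlled logarithmic derivative. Stationary phase then has a *relative* error, which can be absorbed.
2. One nested family of cutoffs serves all frequencies. This gives an $L^2$ bound for a single measure.
3. Pairs of points are sampled from random $k$-dimensional slices, in the spirit of the Marstrand–Mattila slicing theorems. This replaces the radial projection theorems.

The proof of Theorem 1 is self-contained.

## 2. An $L^2$ estimate and its consequences

Let $\mathcal D_n$ be the half-open dyadic cubes of side $2^{-n}$; we call $n$ the *depth*. Let $Q_n(x)\in\mathcal D_n$ be the cube containing $x$. Write $c_Q$ for the centre of $Q$, and $3Q$ for the union of $Q$ and its neighbours. The sets
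$$\mathcal W_n=\{(x,y):y\in3Q_{n-1}(x)\setminus3Q_n(x)\}$$
partition $\{x\ne y\}$, and $2^{-n}\le|x-y|\lesssim2^{-n}$ on $\mathcal W_n$. Each $\mathcal W_n$ is a union of products of depth-$n$ cubes, in which every cube occurs $O(1)$ times.

Let $S=S^{d-1}$ and $e_{xy}=(x-y)/|x-y|$. A *weight* is a Borel function $g:\mathbb R^d\times S\to[0,1]$ that is even in the second variable. For a compactly supported probability $\mu$, put
$$d\Pi_n[g]=\mathbf 1_{\mathcal W_n}\,|x-y|^{-(d-1)/2}\,g(x,e_{xy})\,g(y,e_{xy})\,d\mu(x)\,d\mu(y).$$
Let $\tau_n[g]$ be the image of $\Pi_n[g]$ under $(x,y)\mapsto|x-y|$. Put
$$\rho_n(x)=2^{kn}\mu(3Q_n(x)),\qquad\Lambda_n=\sup_{m\ge n}\sup_x\rho_m(x).$$
For $f\ge0$ on $S$, let $\langle f\rangle$ be the supremum of $\int f\,d\xi$ over measures $\xi$ on $S$ satisfying $\xi(B(w,r))\le r^k$ for all $w\in S$ and $r>0$.

**Theorem 6.** *There is $a_0=a_0(d)$ with the following property. Let $b\in\mathbb Z$ satisfy $\Lambda_b<\infty$, and let $a\ge a_0$ be an integer. Then there is a weight $G$ such that $\langle1-G(x,\cdot)\rangle\le a^{-10}$ outside a set of $\mu$-measure at most $a^{-10}$, and*
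$$\int_{\mathbb R}|\widehat{\tau_b[G]}|^2\le\sum_{j\ge0}e^{C\Phi(a+j)}\,\Lambda_b\,\Lambda_{b+\lfloor j/2\rfloor}.$$

Sections 3–6 prove Theorem 6. We first deduce the results above.

### Proof of Theorem 1

*Localization.* The number $M_0=\sup_{x,r}\mu(B(x,r))r^{-k}$ lies in $[1,\infty)$. Choose a ball of radius $r_1\le1$ on which this ratio is at least $M_0/2$. If $c$ is small, then $r_1>\delta$.

Restrict $\mu$ to this ball, normalize, and rescale to the unit ball. The new measure satisfies $\mu(B(x,r))\le2r^k$ for all $r$. It also satisfies the ball hypothesis with $\delta/r_1$ and $2\omega_n$ in place of $\delta$ and $\omega_n$. Both sides of the conclusion scale linearly, so it suffices to treat the new measure.

Convolution with a smooth probability density preserves the ball bounds. By compactness, the lengths of the distance sets of shrinking neighbourhoods of $E$ tend to $|\Delta E|$. We may therefore assume that $\mu$ has a smooth density $\varphi$ supported in $B(0,2)$. Choose $m$ with $2^{-m}\le\delta<2^{1-m}$. Then
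$$\Lambda_n\lesssim1\quad(n\in\mathbb Z),\qquad\Lambda_{m+n}\lesssim\omega_n\quad(n\ge0).\tag{2.1}$$

*Random slices.* Let $V$ be a uniformly random $k$-dimensional subspace, and let $\Gamma_V(x)=\int_{x+V}\varphi\,d\mathcal H^k$. Define a symmetric measure $\pi$ on pairs by
$$\int f\,d\pi=\mathbb E_V\int_{\{\Gamma_V\ge c_1\}}\frac1{\Gamma_V(x)}\int_{x+V}f(x,y)\varphi(y)\,d\mathcal H^k(y)\,d\mu(x).$$
It has three properties.

* Its mass is at least $3/4$ if $c_1=c_1(d)$ is small. Indeed, $\mu\{\Gamma_V<c_1\}=\int_{V^\perp}\Gamma_V\mathbf 1_{\Gamma_V<c_1}\lesssim c_1$.
* We have $d\pi\lesssim|x-y|^{-k}d\mu\,d\mu$. Indeed, polar coordinates give $\mathbb E_V\int_Vf=C\int f(z)|z|^{-k}dz$.
* Given $x$, the direction $e_{xy}$ lies in $B(w,r)$ with probability at most $\mathbb P(\operatorname{dist}(w,V)\le r)\lesssim r^k$.

The second property gives $\pi(\mathcal W_n)\lesssim\Lambda_{n-1}$. Hence $\sum_{n>m}\pi(\mathcal W_n)\le1/4$ if $c$ is small. So there is $i\ge0$ with $\pi(\mathcal W_{m-i})\ge\frac14(1+i)^{-2}$.

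Apply Theorem 6 with $b=m-i$ and $a=a_1+i$, where $a_1=a_1(d)$ is large. By symmetry and the third property,
$$\int\big(1-G(x,e_{xy})G(y,e_{xy})\big)\,d\pi\le Ca^{-10}\le\tfrac18(1+i)^{-2}.$$
By the second property, $\tau=\tau_b[G]$ has mass $\gtrsim2^{-b/2}(1+i)^{-2}$.

Split the sum in Theorem 6 at $j=2i$, and use (2.1) and the subadditivity of $\Phi$. This gives
$$\int|\hat\tau|^2\lesssim e^{C\Phi(i)}\Big(1+\sum_ne^{C\Phi(n)}\omega_n\Big).$$
We may assume that the right side is finite. Since $\tau$ is carried by $\Delta E$, Plancherel and Cauchy–Schwarz give $|\Delta E|\gtrsim\tau(\mathbb R)^2/\int|\hat\tau|^2$. The theorem follows because $2^{-b}(1+i)^{-4}e^{-C\Phi(i)}\gtrsim2^{-m}$. ∎

### Proof of Corollary 2

Scale so that $D=1$. Take $\delta=(c\varepsilon/(2A))^{1/\varepsilon}$ and $\omega_n=A\delta^\varepsilon2^{-\varepsilon n}$. Then $\sum\omega_n\le c$. Considering separately $n$ above and below a large multiple of $\varepsilon^{-2}\log(2/\varepsilon)$ gives
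$$C\Phi(n)\le\varepsilon n/2+C'\varepsilon^{-1}\log(2/\varepsilon).$$
So the denominator in Theorem 1 is at most $(2/\varepsilon)^{C''/\varepsilon}$. ∎

### Proof of Corollary 3

Frostman's lemma for general gauges [C, Ch. II] gives a probability on $E$ with $\mu(B(x,r))\le Kh(r)$ for small $r$. We may take it supported in a unit ball. Let the constant in $h$ be twice the constant $C$ of Theorem 1. For $\delta=2^{-m}$ we can then take $\omega_n=Ke^{-(2\log2)C\Phi(n+m)}$. For large $m$ we have $\sum\omega_n\le c$, and $\sum e^{C\Phi(n)}\omega_n<\infty$ because $2\log 2>1$. ∎

### Proof of Corollary 4

We may assume that $n$ is large. By Chebyshev's inequality, we can keep at least half of $P$ so that every $r$-ball contains at most $1+2An(2r)^s$ of the kept points. Convolve the uniform measure on these points with the uniform measure on a disc of radius $\theta=n^{-1}e^{C'\Phi(\log n)}$. The result satisfies
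$$r^{-1}\mu(B(x,r))\lesssim Ar^{s-1}+(n\theta)^{-1}\min(1,r/\theta).$$
If $C'$ is large, the second term contributes $o(1)$ to both sums in Theorem 1. Taking $\delta=\delta(s,A)$ small, we find that the $2\theta$-neighbourhood of $\Delta P$ has length at least $c_{s,A}$. A maximal $\theta$-separated subset of $\Delta P$ therefore has at least $c_{s,A}/(6\theta)$ elements. ∎

## 3. Two energies

A dyadic dilation multiplies both sides of the inequality in Theorem 6 by the same factor. So we assume $b=a$. From now on all depths are at least $a\ge a_0$, and $a_0$ is as large as needed.

### Smooth weights

Let $M\ge1$. Call an even function $\psi:S\to(0,\infty)$ *$M$-smooth* if the following holds for every $w\in S$ and every group $R_\theta$ of rotations in a 2-plane: the function $\theta\mapsto\log\psi(R_\theta w)$ extends holomorphically to $|\operatorname{Im}\theta|\le1/M$, with derivative bounded by $M$.

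Under multiplication the constants $M$ add. A weight $g$ is $M$-smooth if each $g(x,\cdot)$ is $M$-smooth or identically zero.

**Lemma 7.** *Let $T$ be the integral, against a finite positive measure, of kernels $(1+|Bw|^2)^{-j}$, where $1\le j\le d$ and the $B$ are real linear maps with $\|B\|\le M$. Then $(1+T)^{-1}$ is $O(1+M)$-smooth.*

*Proof.* If $|\operatorname{Im}\zeta|\le c/(1+M)$, then $u=BR_\zeta w$ has $|\operatorname{Im}u|\le1/2$. Hence $\operatorname{Re}(1+u\cdot u)\ge3/4+|\operatorname{Re}u|^2$. So $\kappa=(1+u\cdot u)^{-j}$ satisfies $|\kappa'|\lesssim M|\kappa|$. After decreasing $c$, we get $|\arg\kappa|\le1$, and therefore $|\kappa'|\lesssim M\operatorname{Re}\kappa$. Integrating gives $\operatorname{Re}T\ge0$ and $|T'|\lesssim M|1+T|$. ∎

**Lemma 8.** *Let $\psi$ be $M$-smooth, $e\in S$ and $t\ge CM^2$. Then*
$$I(t):=\int_Se^{itw\cdot e}\,\frac{1+w\cdot e}2\,\psi(w)\,dw=t^{-\frac{d-1}2}\psi(e)\Big((c_d+m_+(t))e^{it}+m_-(t)e^{-it}\Big),$$
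*where $c_d\ne0$ is a constant and $|m_\pm|+t|m_\pm'|\lesssim Mt^{-1/2}$. Moreover, $\int_Se^{itw\cdot e}\psi\,dw=2\operatorname{Re}I(t)$.*

*Proof.* The last identity follows from the substitution $w\mapsto-w$. For constant $\psi$, the integral $I(t)$ is a multiple of $t^{1-k}(J_{k-1}(t)+iJ_k(t))$, and the claim is the classical Bessel asymptotics.

It remains to treat $\psi-\psi(e)$. Since $d$ is even, its contribution is a constant times the average, over unit vectors $u\perp e$, of
$$\int_{-\pi/2}^{3\pi/2}e^{it\cos\theta}\,(1+\cos\theta)\,\beta(\theta)\sin^{d-2}\theta\,d\theta,\qquad\beta(\theta)=\psi(e\cos\theta+u\sin\theta)-\psi(e).$$
By periodicity we may move the contour to $\zeta=\theta-i\operatorname{sgn}(\sin\theta)\min(|\sin\theta|,1/M)$. For $|\theta|\le\pi/2$, put $s=\sqrt t\,|\theta|$. Then
$$|\beta(\zeta)|\le2M|\theta|e^{2M|\theta|}\psi(e),\qquad|e^{it\cos\zeta}|\le e^{-c\min(s^2,s)},$$
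and also $|\sin\zeta|\lesssim|\theta|$ and $t|\cos\zeta-1|\lesssim s^2$.

Extract the factor $e^{it}$ from this half of the integral. What remains, and its image under $t\partial_t$, are bounded by
$$C\psi(e)Mt^{-d/2}\int_0^\infty s^{d-1}(1+s^2)\,e^{2Mt^{-1/2}s-c\min(s^2,s)}\,ds\lesssim\psi(e)Mt^{-d/2}.$$
Since $\beta(\pi)=0$, the other half is treated in the same way, with the factor $e^{-it}$. ∎

### The energies

For a finite measure $\tau$ on $\mathbb R$, put
$$\|\tau\|_v^2=\int(1-2^{-v}|r|)_+\,|\hat\tau(r)|^2\,dr.$$
The Fejér kernel is nonnegative and decays quadratically. Hence
$$|\tau'|\le\tau\ \Longrightarrow\ \|\tau'\|_v\le\|\tau\|_v,\qquad\quad\|\tau\|_v^2\asymp2^v\sum_I\tau(I)^2\quad(\tau\ge0),\tag{3.1}$$
where $I$ runs over the dyadic intervals of length $2^{-v}$.

Let $\mathcal J_v=[2^vv^{-3},2^{v+2}]$. Let $\Psi_v$ be the indicator of $[2^vv^{-2}/8,\,2^{v+1}]$ convolved with $v^2$ copies of the uniform probability on $[-2^vv^{-4}/16,\,2^vv^{-4}/16]$. Then $0\le\Psi_v\le\mathbf 1_{\mathcal J_v}$, and $\Psi_v=1$ on $[2^vv^{-2}/4,\,2^v]$. Also,
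$$|\widehat{\Psi_v}(s)|\le2^{v+1}e^{-v^2}\qquad(|s|\ge v^52^{-v}).\tag{3.2}$$

For a weight $g$ and a Borel function $f$ with $|f|\le1$, put
$$U_Q(r,w)=\int_Qe^{irw\cdot x}g(x,w)f(x)\,d\mu(x),\qquad\sigma_n(r)=\sum_{Q\in\mathcal D_n}\int_S|U_Q(r,w)|^2\,dw,$$
$$H(n,v;g)=\sup_{|f|\le1}\ 2^{(d-1)v}\int\Psi_v\,\sigma_n^2\,dr.$$

**Lemma 9.**

(i) *If $g$ is $2^{(v-n)/2}v^{-10}$-smooth, then*
$$\|\tau_n[g]\|_v^2\le(1+v^{-2})\,\|\tau_n[g]\|_{v-1}^2+CH(n,v;g).$$

(ii) *If $n<h$ and $g$ is $2^{(v-h)/2}v^{-10}$-smooth, then*
$$H(n,v;g)\le v^C\Big(H(h,v;g)+\max_{n<b\le h}\|\tau_b[g]\|_v^2\Big).$$

*Proof.* Suppose that $|m(x,y,r)|+r|\partial_rm(x,y,r)|\le\gamma$ for $r\in\mathcal J_v$. Then
$$\Big\|\int e^{\pm ir|x-y|}\,m\,d\Pi_n[g]\Big\|_{L^2(\mathcal J_v)}\lesssim\gamma\,(\log v)\,\|\tau_n[g]\|_v.\tag{3.3}$$
If $m$ is independent of $r$, this follows from (3.1) at depth $v+3$, without the logarithm. In general, write $m(r)=m(r_0)+\int_{r_0}^r\partial_rm$ and apply Minkowski's inequality.

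(i) Let $\tau=\tau_n[g]$. For $u\ge0$,
$$(1-u)_+\le(1+\tfrac12v^{-2})(1-2u)_++\mathbf 1_{[v^{-2}/4,\,1]}(u).$$
So it suffices to prove
$$\int_{2^vv^{-2}/4}^{2^v}|\hat\tau|^2\lesssim H(n,v;g)+v^{-16}\|\tau\|_v^2,\tag{3.4}$$
because the last term can then be absorbed. Put
$$Y(r)=\iint_{\mathcal W_n}\int_Se^{irw\cdot(x-y)}\,\frac{1+w\cdot e_{xy}}2\,g(x,w)g(y,w)\,dw\,d\mu(x)\,d\mu(y).$$
Apply Lemma 8 with $t=r|x-y|\ge2^{v-n}v^{-3}$, and then (3.3) with $\gamma=Cv^{-17/2}$. This shows that $r^{(d-1)/2}Y(r)-c_d\hat\tau(-r)$ has norm $\lesssim v^{-8}\|\tau\|_v$ in $L^2(\mathcal J_v)$.

On $\mathcal W_n$ we can write $e_{xy}=\int e^{iz\cdot(x-y)}\kappa(z)\,dz$ with $\|\kappa\|_1\lesssim1$. To see this, apply Fourier inversion to $x/|x|$ times a smooth cutoff to an annulus. Now split $\mathcal W_n$ into products of cubes and apply Cauchy–Schwarz in $w$. This bounds $|Y(r)|$ by a superposition, of total mass $O(1)$, of the functions $\sigma_n(r)$ formed with $f(x)=e^{iz\cdot x}$. Minkowski's inequality gives (3.4).

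(ii) Expand $\sigma_n$ as an integral over pairs $(x,y)$ lying in a common depth-$n$ cube. By Cauchy–Schwarz, the pairs with $y\in3Q_h(x)$ contribute at most $3^d\sigma_h$ in modulus. Every other pair lies in some $\mathcal W_b$ with $n<b\le h$. By Lemma 8, the contribution of each $b$ is $r^{-(d-1)/2}$ times a sum of two integrals as in (3.3), with $\gamma\lesssim1$. Since $2^v/r\le v^3$ on $\mathcal J_v$, the claim follows. ∎

## 4. Profiles and tests

### Profiles

Call $x$ *regular* if
$$0<\mu(3Q_n(x))\le m^{13}\,2^{d(m-n)}\,\mu(Q_m(x))\qquad\text{for all }a\le n\le m.$$
For fixed $n$ and $m$, the points violating this have measure at most $3^dm^{-13}$. So the irregular points have measure at most $a^{-10}$. For regular $x$,
$$2^{-k(m-n)}\le\rho_n(x)/\rho_m(x)\le m^{13}2^{k(m-n)}\qquad(a\le n\le m).\tag{4.1}$$

Divide the depths into *blocks* $[n_i,n_{i+1})$, where $n_0=a$ and $n_{i+1}=n_i+\lceil\Phi(n_i)\rceil$. At most $C\sqrt{N/\log N}$ blocks meet $[a,N]$, and each of them has at most $\lceil\Phi(N)\rceil$ elements.

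Fix a regular point $x_0$. Its *profile* consists of the following data:

* the cube $X=Q_a(x_0)$;
* in each block, the *node*, which is the first depth at which $\rho_n(x_0)$ attains its maximum over the block;
* the function $\lambda(n)$, equal on each block to the least power of two that is at least this maximum.

We have $\lambda\le2\Lambda_a$. By (4.1), for $n,m\in[a,v]$,
$$\lambda(n)\le2^{C\Phi(v)}\rho_n(x_0),\qquad\lambda(n)\le2^{C(|n-m|+\Phi(v))}\lambda(m).\tag{4.2}$$
The profile stays fixed until the end of Section 6.

Let $F_v$ be the set of $x\in X$ such that
$$\rho_n(x)\le\lambda(n)\ \text{ for }a\le n\le v,\qquad\mu(Q_p(x))\ge\tfrac12p^{-13}2^{-kp}\lambda(p)\ \text{ for all nodes }p\le v.\tag{4.3}$$
The set $F_v$ is a union of depth-$v$ cubes. It decreases with $v$ and contains $x_0$.

### Tests

A *test* of length $\ell$ is a pair $(p,\ell)$ such that $p$ is a node, $1\le\ell\le p-a$, and $\lambda\le\lambda(p)$ on every block contained in the open interval $(p-\ell,p+\ell)$. Shortening a test gives a test. Put
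$$K^-=\frac{\max_{[p-\ell,p]}\lambda}{\lambda(p)},\qquad K^+=\frac{\max_{[p,p+\ell]}\lambda}{\lambda(p)}.$$

Let $P\in\mathcal D_p$ with $P\subset F_p$. Put $L=p^{30}$ and $\nu_P=\mu|_{P\cap F_{p+\ell}}$, and define
$$S_P^-(w)=\int_{Q_{p-\ell}(c_P)}\big(1+|2^pL^{-1}(y-c_P)\wedge w|^2\big)^{-d}\,d\mu(y),$$
$$S_P^+(w)=\iint\big(1+|2^{p+\ell}L^{-1}(y-y')\cdot w|^2\big)^{-1}\,d\nu_P(y)\,d\nu_P(y').$$
Here $|z\wedge w|$ is the distance from $z$ to the line $\mathbb Rw$. Thus $S_P^-$ measures mass in a tube, and $S_P^+$ measures collisions under a projection. With the convention $0/0=0$, put
$$g_{p,\ell}(x,w)=\Big(1+p^{-13}\frac{S_P^-(w)}{\langle S_P^-\rangle}+p^{-13}\frac{S_P^+(w)}{\langle S_P^+\rangle}\Big)^{-1}\qquad(x\in P).$$
Put $g_{p,\ell}=1$ for $x\notin F_p$. Clearly
$$\langle1-g_{p,\ell}(x,\cdot)\rangle\le2p^{-13}.\tag{4.4}$$

**Lemma 10.** *For $x\in P$:*

(a) *$g_{p,\ell}(x,w)\,S_P^-(w)\le p^CK^-\,2^{-kp}\lambda(p)$.*

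(b) *$g_{p,\ell}(x,w)\,S_P^+(w)\le p^CK^+\,2^{-\ell}\mu(P)^2$.*

*Moreover:*

(c) *If $\ell_*\ge2\sqrt v$, then any product of the $g_{p,\ell}$ over distinct tests with $p+\ell\le v$ and $\ell\le\ell_*$ is $2^{\ell_*}v^{-10}$-smooth.*

*Proof.* We have $g_{p,\ell}S_P^\pm\le p^{13}\langle S_P^\pm\rangle$, so for (a) and (b) it suffices to bound $\langle S_P^\pm\rangle$.

(a) The cap condition gives $\langle(1+|z\wedge w|^2)^{-d}\rangle\lesssim\min(1,|z|^{-k})$. Hence
$$\langle S_P^-\rangle\lesssim L^k\,2^{-kp}\sum_{n=p-\ell}^p\rho_n(c_P).$$
Now use (4.3).

(b) Let $\nu$ be $\nu_P$ rescaled to the unit cube. Put $R=2^\ell$ and $\gamma=K^+2^{-kp}\lambda(p)$. By (4.3), for $n\ge0$,
$$\int_{|z|\le2^n}|\hat\nu|^2\lesssim2^{dn}\sum_{Q\in\mathcal D_n}\nu(Q)^2\le2^{dn-k\min(n,\ell)}\,\gamma\,\mu(P).$$
Fourier inversion gives
$$S_P^+(w)\le\frac{L^2}{2R}\int|\hat\nu(rw)|^2e^{-|r|/R}\,dr.$$

Let $\xi$ satisfy the cap condition. The image of $e^{-|r|/R}dr\,d\xi(w)$ under $(r,w)\mapsto rw$ gives $B(z,1)$ mass $\lesssim(1+|z|)^{-k}(1+|z|/R)^{-d}$. Since $\nu$ lives in the unit cube, $|\hat\nu|^2\lesssim|\hat\nu|^2*(1+|\cdot|)^{-4d}$. Therefore
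$$\int S_P^+\,d\xi\lesssim\frac{L^2}R\int|\hat\nu(z)|^2(1+|z|)^{-k}(1+|z|/R)^{-d}\,dz\lesssim\frac{L^2}R(\ell+1)\,\gamma\,\mu(P).$$
The last step uses $d=2k$. Finally, $\gamma\le2p^{13}K^+\mu(P)$ by (4.3).

(c) There are at most $v^2$ factors, and each is $O(1+2^\ell p^{-30})$-smooth by Lemma 7. Either $p\ge\ell\ge\sqrt v$, or $\ell\le\ell_*-\sqrt v$. In both cases $1+2^\ell p^{-30}\lesssim2^{\ell_*}v^{-15}$. ∎

For $a\le m\le n\le v$, define
$$g^m_{n,v}=\mathbf 1_{F_v}\prod g_{p,\ell},$$
where the product is over the tests with $[p-\ell,p+\ell]\subset[m,v]$ and $p>n$. Put
$$g_{n,v}=g^n_{n,v},\qquad\mathsf D(n,v)=\|\tau_n[g_{n,v}]\|_v^2,\qquad\mathsf H^m(n,v)=H(n,v;g^m_{n,v}).$$
By (4.3), $\sum_{Q\in\mathcal D_n}\mu(Q\cap F_v)^2\le2^{-kn}\lambda(n)\mu(X)$. This gives the trivial bound
$$\mathsf D(n,v)+\mathsf H^m(n,v)\lesssim2^{d(v-n)}\lambda(n)^2\mu(X)^2.\tag{4.5}$$

## 5. Two reductions

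**Lemma 11 (removing coarse scales).** *Let $(p,\ell)$ be a test with $h:=p-\ell\ge m$. Suppose that $v-p\ge\max(\ell,2\sqrt v)$ and that every test in $g^m_{h,v}$ has length at most $v-p$. Then*
$$\mathsf H^m(h,v)\le v^CK^-\,\mathsf H^m(p,v)+\mu(X)^2\min_{[a,v]}\lambda^2.$$

*Proof.* Fix $f$. Form $U_P$ and $\sigma=\sigma_h$ with the weight $g=g^m_{h,v}$. Form $U_P'$ and $\sigma'=\sigma_p$ with the weight $g^m_{p,v}$. The omitted factors are constant in $x$ on each $P\in\mathcal D_p$, so
$$|U_P(r,w)|\le g_{p,\ell}(c_P,w)\,|U'_P(r,w)|.$$
Let $\Sigma=\sum_{Q\in\mathcal D_h}\mu(Q\cap F_v)^2\le\lambda(h)\mu(X)$. Then $\sigma,\sigma'\lesssim\Sigma$.

For $\phi\in S$ let
$$\chi_\phi(w)=c_\ell\, e^{4^\ell(w\cdot\phi-1)}=c_\ell\, e^{-4^\ell|w-\phi|^2/2},$$
normalized to have integral one in each variable. Then
$$\sigma(r)=\int_S\sum_{P,P'}Y_{PP'}(r,\phi)\,d\phi,\qquad Y_{PP'}=\int_S\chi_\phi\,U_P\overline{U_{P'}}\,dw.$$
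The sum is over depth-$p$ cubes that meet $F_v$ and lie in a common depth-$h$ cube. Call $P,P'$ *aligned* if $|(c_P-c_{P'})\wedge\phi|\le v^62^{-p}$.

*Step 1: pairs that are not aligned.* Let $x\in P$, $y\in P'$ and $z=x-y$. Let $u$ be the unit vector along the component of $z$ orthogonal to $\phi$. Let $R_\theta=e^{\theta\Omega}$ be the rotations in the plane of $\phi$ and $u$, with $\Omega\phi=u$.

In the integral $\int_Se^{irw\cdot z}\chi_\phi(w)g(x,w)g(y,w)\,dw$, replace $w$ by $R_\zeta w$. The result is holomorphic in $\zeta$ and constant for real $\zeta$, so it is constant. By Lemma 10(c) we may take $\zeta=i\vartheta$ with $\vartheta=2^{p-v}\le2^{-\ell}$. This increases $|g|$ and $|\chi_\phi|$ by at most bounded factors. For $r\in\mathcal J_v$, the exponential has modulus
$$\exp\big(-r\sinh\vartheta\ \Omega w\cdot z\big)\le\exp\big(-v^2+C2^\ell|w-\phi|\big),$$
because $\Omega w\cdot z\ge u\cdot z-|z||w-\phi|\ge2^{-p}(v^6-C-C2^\ell|w-\phi|)$. Hence
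$$|Y_{PP'}|\lesssim e^{-v^2}\mu(P\cap F_v)\,\mu(P'\cap F_v).$$

*Step 2: a pointwise bound.* If $P'$ is aligned with $P$ and $y\in P'$, then $|(y-c_P)\wedge w|\lesssim2^{-p}(v^6+2^\ell|w-\phi|)$ for every $w$. Let $\deg P$ be the number of such $P'$. The lower bound in (4.3) and Lemma 10(a) give
$$g_{p,\ell}(c_P,w)\deg P\le v^CK^-(1+2^\ell|w-\phi|)^{2d}.$$
Use $2|Y_{PP'}|\le Y_{PP}+Y_{P'P'}$ for aligned pairs and Step 1 for the others. Integrating in $\phi$ gives
$$\sigma\le v^CK^-\sigma'+Ce^{-v^2}\Sigma\qquad\text{on }\mathcal J_v.\tag{5.1}$$

*Step 3: orthogonality in $r$.* We claim that
$$\int\Psi_v\,\sigma\sigma'\le v^C\int\Psi_v\,\sigma'^2+C2^ve^{-v^2/4}\Sigma^2.\tag{5.2}$$
Pairs with $|c_P-c_{P'}|\le2v^62^{-p}$ contribute at most $v^C\sigma'$ to $\sigma$. Pairs that are not aligned are covered by Step 1. The remaining pairs satisfy $|(c_P-c_{P'})\cdot\phi|\ge v^62^{-p}$.

For these pairs, the region $|w-\phi|>v2^{-\ell}$ has $\chi_\phi$-mass $\lesssim e^{-v^2/4}$. In the complementary region, $|w\cdot(x-y)|\ge\frac12v^62^{-p}$. Also, $\sigma'$ is the Fourier transform of a measure of total variation $\lesssim\Sigma$ supported in $[-C2^{-p},C2^{-p}]$. Integrating first in $r$ and applying (3.2) proves (5.2).

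Multiply (5.1) by $\Psi_v\sigma$, integrate, and apply (5.2). By (4.2), all values of $\lambda$ on $[a,v]$ agree up to a factor $2^{Cv}$. So the total error is at most $2^{Cv}e^{-v^2/4}\mu(X)^2\min_{[a,v]}\lambda^2$, which proves the lemma. ∎

**Lemma 12 (removing fine scales).** *Let $(p,\ell)$ be a test, let $v=p+\ell$, and suppose that $p-n\ge\max(\ell,2\sqrt v)$. Then*
$$\mathsf D(n,v)\le v^CK^+\,\mathsf D(n,p).$$

*Proof.* We have $g_{n,v}\le\mathbf 1_{F_v}\,g_{p,\ell}\,g_{n,p}$. The last two factors are constant in $x$ on depth-$p$ cubes, and they are $2^{p-n}$-smooth by Lemma 10(c).

Let $P\times P'\subset\mathcal W_n$ be a product of depth-$p$ cubes meeting $F_v$, and let $\phi$ be the direction of $c_P-c_{P'}$. On $P\times P'$ we have $|e_{xy}-\phi|\lesssim2^{n-p}$. So those two factors, evaluated at $e_{xy}$, are comparable to their values at $\phi$. Also
$$|x-y|=\phi\cdot(x-y)+O(2^{n-2p})=\phi\cdot(x-y)+O(2^{-v}).$$
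By (3.1), for each $y\in P'$ the image of $\nu_P$ under $x\mapsto|x-y|$ therefore has $\|\cdot\|_v^2\lesssim2^vS_P^+(\phi)$.

Let $\tau_{PP'}$ be the part of $\tau_n[g_{n,v}]$ coming from $P\times P'$, and let $m_{PP'}=\Pi_n[g_{n,p}](P\times P')$. Averaging in $y$ and using Lemma 10(b), we obtain
$$\|\tau_{PP'}\|_v^2\lesssim m_{PP'}^2\,\frac{g_{p,\ell}(c_P,\phi)^2}{\mu(P)^2}\,2^vS_P^+(\phi)\le v^CK^+\,2^p\,m_{PP'}^2.$$

Group the pairs according to the dyadic interval $I$ of length $2^{-p}$ containing $|c_P-c_{P'}|$. The distances in a group lie within $O(2^{-p})$ of $I$. Use the triangle inequality within each group and (3.1) between groups. This gives
$$\mathsf D(n,v)\le v^CK^+\,2^p\sum_I\Big(\sum_{|c_P-c_{P'}|\in I}m_{PP'}\Big)^2\lesssim v^CK^+\,\mathsf D(n,p).\qquad∎$$

## 6. The induction

Fix $N\ge a$ and put $q=\lceil\Phi(N)\rceil\ge2\sqrt N$. For $[n,v]\subset[a,N]$ with $v-n\ge5q$, define
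$$W(n,v)=\max\{\lambda(r)\lambda(s):n\le r,\ r+2q\le s\le v\}.$$
This is OpenAI's potential in multiplicative form. It does not increase when the interval shrinks.

Let $Z=2^{C_1q}\mu(X)^2$, with $C_1$ large. By (4.2) and (4.5),
$$\mathsf D(n',v')+\mathsf H^m(n',v')\le Z\,W(n,v)\quad\text{if }[n',v']\subset[n,v]\text{ and }v'-n'\le10q.\tag{6.1}$$

**Proposition 13.** *There is a constant $C_2$ such that the following holds. If $v-n\ge5q$ and the open interval $(n,v)$ contains at most $j$ nodes, then*
$$\mathsf D(n,v)\le N^{2jC_2}Z\,W(n,v),\qquad\mathsf H^m(n,v)\le N^{(2j+1)C_2}Z\,W(n,v)\quad(a\le m\le n).$$

*Proof.* We use induction on $j$, proving the bound for $\mathsf D$ first. By (6.1) we may assume $v-n>10q$, which forces $j\ge1$. In each use of Lemma 11 below, the additive error is at most $ZW(n,v)$.

*The bound for $\mathsf D$.* Among the blocks contained in $(n,v)$, choose one with the largest $\lambda$, and let $p$ be its node. Then $(p,\ell)$ is a test whenever $\ell\ge1$ and $[p-\ell,p+\ell]\subset[n,v]$. Put
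$$t=\max\big(n+10q,\ \min(v,2p-n)\big).$$
Apply Lemma 9(i) at the depths $u\in(t,v]$. Its smoothness hypothesis holds by Lemma 10(c). Since $g_{n,u}\le g_{n,u-1}$ and $\prod(1+u^{-2})<\infty$, we get
$$\mathsf D(n,v)\lesssim\mathsf D(n,t)+\sum_{t<u\le v}\mathsf H^n(n,u).$$

For $u$ in this sum, $u>2p-n$, so $u-p\ge(u-n)/2\ge5q$. Lemma 11 with the test $(p,p-n)$ bounds $\mathsf H^n(n,u)$ by $N^CK^-\mathsf H^n(p,u)$ plus the additive error.

Let $(r,s)$ attain $W(p,u)$. The block of $r$ lies in $(n,v)$, so $\lambda(r)\le\lambda(p)$. Replacing $r$ by a maximizer of $\lambda$ on $[n,p]$ shows that
$$K^-W(p,u)\le W(n,v).$$

If $t=n+10q$, then (6.1) bounds $\mathsf D(n,t)$. Otherwise $p<t\le2p-n$, so $p-n\ge(t-n)/2\ge5q$. Lemma 12 with the test $(p,t-p)$ gives $\mathsf D(n,t)\le N^CK^+\mathsf D(n,p)$.

Let $(r,s)$ attain $W(n,p)$. The block of $s$ lies in $(n,v)$, so $\lambda(s)\le\lambda(p)$. Replacing $s$ by a maximizer of $\lambda$ on $[p,t]$ shows that
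$$K^+W(n,p)\le W(n,v).$$

The intervals $(p,u)$ and $(n,p)$ contain at most $j-1$ nodes. The bound for $\mathsf D$ follows if $C_2$ is large.

*The bound for $\mathsf H$.* Let $\ell$ be the maximum of $5q$ and the lengths of the tests in $g^m_{n,v}$. Put $h=\max(n,v-2\ell)$. Then
$$\mathsf H^m(n,v)\le N^C\Big(\mathsf H^m(h,v)+\max_{n<b\le h}\mathsf D(b,v)\Big).$$
This is trivial if $h=n$. Otherwise it follows from Lemmas 9(ii) and 10(c) and two observations. First, $g^m_{n,v}\le g_{b,v}$. Second, factors with node at most $h$ are constant on depth-$h$ cubes and bounded by one, so deleting them increases $\sigma_h$.

The terms $\mathsf D(b,v)$ have just been bounded. If $\ell=5q$, then (6.1) bounds $\mathsf H^m(h,v)$. Otherwise $g^m_{n,v}$ contains a test $(p,\ell)$, with $p>n$ and $v-p\ge\ell>5q$. If $p\le h$, then $(h,v)$ contains at most $j-1$ nodes, and the induction hypothesis applies.

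Suppose that $p>h$. Then $p-h\le p-v+2\ell\le\ell$, so $(p,p-h)$ is a test. Lemma 11 applies to it and bounds $\mathsf H^m(h,v)$ by $N^CK^-\mathsf H^m(p,v)$ plus the additive error. Since $(p,v)$ contains at most $j-1$ nodes, it remains to show that $K^-W(p,v)\le W(n,v)$.

This is clear if $K^-=1$. Otherwise let $z$ maximize $\lambda$ on $[h,p]$. Because $(p,\ell)$ is a test, $\lambda\le\lambda(p)$ on $[p-\ell+q,\,p+\ell-q]$. Hence $h\le z<p-\ell+q$, and so $v\le h+2\ell<p+\ell+q$. If $(r,s)$ attains $W(p,v)$, then $p\le r\le v-2q<p+\ell-q$. Thus $\lambda(r)\le\lambda(p)$, and
$$K^-\lambda(r)\lambda(s)\le\lambda(z)\lambda(s)\le W(n,v).\qquad∎$$

The next proposition provides decay in the frequency.

**Proposition 14.** *Let $n_*=\lfloor(a+N)/2\rfloor$. Then*
$$\mathsf H^a(a,N)\le e^{C\Phi(N)}\Lambda_a\Lambda_{n_*}\,\mu(X)^2.$$

*Proof.* Let $\beta=\max_{[n_*,N]}\lambda$. By (4.2), $\beta\le2^{Cq}\Lambda_{n_*}$. If $N-a\le10q$, the claim follows from (4.2) and (4.5).

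Otherwise put $p_0=a$. Given $p_i$, consider the blocks that come after the block of $p_i$ and meet $[a,N]$. If $\lambda\le\beta$ on all of them, stop and put $I=i$. If not, let $p_{i+1}$ be the node of one with the largest $\lambda$.

In the latter case $p_{i+1}<n_*$, and $(p_{i+1},\,p_{i+1}-p_i)$ is a test. Every test contained in $[a,N]$ has length at most $(N-a)/2\le N-p_{i+1}$. So Lemma 11 passes from $\mathsf H^a(p_i,N)$ to $\mathsf H^a(p_{i+1},N)$, with
$$K_i^-=\frac{\max(\lambda(p_i),\lambda(p_{i+1}))}{\lambda(p_{i+1})}.$$
Since $\lambda(p_1)\ge\lambda(p_2)\ge\cdots$, the products telescope:
$$K_0^-\cdots K_{i-1}^-\le2\Lambda_a/\lambda(p_i).$$
Each additive error, multiplied by the preceding product, is therefore at most $2\Lambda_a\beta\,\mu(X)^2$.

By the stopping rule, $W(p_I,N)\le\max(\lambda(p_I),\beta)\,\beta$. Also $\lambda(p_I)>\beta$ if $I>0$. In either case,
$$K_0^-\cdots K_{I-1}^-\,W(p_I,N)\le2\Lambda_a\beta.$$
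Now apply Proposition 13 to $\mathsf H^a(p_I,N)$. There are $O(\sqrt{N/\log N})$ nodes, so the accumulated powers of $N$ are at most $e^{C\Phi(N)}$. ∎

### Proof of Theorem 6

For regular $x$, let $G_N(x,w)$ be $g_{a,N}(x,w)$ formed with the profile of $x$ itself. For irregular $x$, let $G_N=0$. The weights $G_N$ decrease to a weight $G$. By (4.4), for regular $x$,
$$\langle1-G(x,\cdot)\rangle\le\sum_{p\ge a}2p^{-12}\le a^{-10}.$$

The weight $g_{a,N}$ depends only on $X$ and on the data of the blocks meeting $[a,N]$. Fix $X$. Each such block has at most $N$ possible nodes and, by (4.1), at most $CN$ possible values of $\lambda$. So the regular points of $X$ fall into at most $e^{C\Phi(N)}$ Borel classes.

Split $f$ among these classes and apply the triangle inequality and Proposition 14. Then sum over $X$, using Minkowski's inequality and $\sum_X\mu(X)=1$. We obtain
$$H(a,N;G_N)\le e^{C\Phi(N)}\Lambda_a\Lambda_{\lfloor(a+N)/2\rfloor}.$$

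Let $N_0=a+\lceil10\sqrt a\rceil$. For $N>N_0$ we have $(N-a)/2\ge2\sqrt N$. So Lemmas 10(c) and 9(i), together with $G_N\le G_{N-1}$, give
$$\|\tau_a[G_N]\|_N^2\le(1+N^{-2})\,\|\tau_a[G_{N-1}]\|_{N-1}^2+CH(a,N;G_N).$$
Trivially $\|\tau_a[G_{N_0}]\|_{N_0}^2\lesssim2^{N_0-a}\Lambda_a^2\le e^{C\Phi(a)}\Lambda_a^2$. Iterate the inequality, use $\|\tau_a[G]\|_N\le\|\tau_a[G_N]\|_N$, and let $N\to\infty$. Monotone convergence completes the proof. ∎

## 7. Proof of Theorem 5

### Parts (a) and (b)

We use a train-track set, a construction due to Katz and Tao [KT]. Let $\rho^{1-\varepsilon}\le1/10$. Choose $\gamma\in[\rho^{1+\varepsilon}/10,\ \rho^{1+\varepsilon}/5]$ so that $m=0.9/\gamma$ is an integer. Then $\gamma\ge\rho^2$. Let $\mu$ be normalized area on
$$E=\bigcup_{-m\le j<m}[j\gamma,\,j\gamma+\rho^2]\times[0,\rho]\subset B(0,1).$$
Using $\min(1,t)\le\min(t,t^\varepsilon)$, we get
$$\mu(B(x,r))\le\frac{2r+\gamma\min(1,2r/\rho^2)}{1.8}\,\min(1,2r/\rho)\le\frac43\Big(\frac2\rho\Big)^\varepsilon r^{1+\varepsilon}.$$

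Distances within one rectangle are at most $2\rho$. Distances between rectangles whose indices differ by $j\ge1$ lie in $[j\gamma-\rho^2,\ j\gamma+\rho^2+\rho^2/(2j\gamma)]$. Summing over $j\le2m$ gives
$$|\Delta E|\lesssim\rho^{1-\varepsilon}\log(1/\rho).$$

Since $\operatorname{diam}E\asymp1$ and $A\asymp\rho^{-\varepsilon}$, letting $\rho\to0$ proves (b). For (a) we may assume that $\eta$ is small. Take $\varepsilon=\eta$ and $\rho=2(2/3)^{1/\eta}$, so that the coefficient in the ball bound equals $2$. This gives the upper bound, and the asymptotic formula follows from Corollary 2.

### Part (c)

We may assume that $D=1$, that $E\subset B(0,1)$, and that $1\le1/\varepsilon-1<p\le2$. Constants may now depend on $\varepsilon$ and $p$.

Localize as in Section 2, with exponent $1/2$ in place of $k$. This gives a radius $r_1\le1$ and a probability $\nu$ on the unit disc with
$$\nu(B(x,r))\le\min(2r^{1/2},\,A'r^{1+\varepsilon}),\qquad A'=2Ar_1^{\varepsilon+1/2}\ge1.$$
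Let
$$\sigma(r)=\int_S|\hat\nu(rw)|^2\,dw=2\pi\iint J_0(r|x-y|)\,d\nu\,d\nu.$$

Wolff's theorem [W] states that, for $1\le\alpha<2$, $\kappa>0$ and $r\ge1$,
$$\sigma(r)\le C_{\alpha,\kappa}\,r^{\kappa-\alpha/2}\iint|x-y|^{-\alpha}\,d\nu\,d\nu.$$
Apply it with $\alpha$ just below $1+\varepsilon$. Also use $|J_0(t)|\lesssim t^{\kappa-1/2}$ together with the first ball bound. For any small $\kappa>0$ this gives
$$\sigma(r)\lesssim r^{\kappa-1/2}\min(1,A'r^{-\varepsilon/2})\le r^{\kappa-1/2}(A'r^{-\varepsilon/2})^{p-1}.$$
The second ball bound gives $\int_R^{2R}\sigma(r)\,r\,dr\lesssim A'R^{1-\varepsilon}$ for $R\ge1$. Hence
$$\int_R^{2R}\sigma^2\,r\,dr\lesssim(A')^p\,R^{\kappa+(1-\varepsilon-p\varepsilon)/2}.$$
The exponent is negative for small $\kappa$, so $\int_0^\infty\sigma^2r\,dr\lesssim(A')^p$.

As in Mattila [M], the unitarity of the Hankel transform shows that the distance measure of $\nu$ is $f(t)\,t\,dt$, with $\int f^2t\,dt=(2\pi)^{-2}\int\sigma^2r\,dr$. By Cauchy–Schwarz and rescaling,
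$$|\Delta E|\gtrsim r_1(A')^{-p}\gtrsim A^{-p}\,r_1^{1-p(\varepsilon+1/2)}\ge A^{-p}.$$
The last step uses $(1/\varepsilon-1)(\varepsilon+1/2)\ge1$, which holds for $\varepsilon\le1/2$. ∎
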